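\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}

\title{Weighted Flow Time Has\\ Randomized Competitive Ratio $\Theta(\log\log W)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to constant factors, the best competitive ratio for preemptive weighted flow time on one machine. Let $n$ bound the number of jobs, and let $W$, $P$, and $D$ bound the ratio between any two weights, sizes, and densities. Lindermayr (2026) recently proved a lower bound of $\Omega(\min\{\log\log W,\log\log\log\min\{P,D,n\}\})$ for randomized algorithms against an oblivious adversary, while the best known upper bound was $O(\log\min\{W,P,D\})$. We give a randomized algorithm that matches the lower bound in all four parameters. We also show that the best deterministic ratio is $\Theta(\min\{\log W,\log\log\min\{P,D,n\}\})$. This improves both the lower bound of Bansal and Chan (SODA~2009) and the upper bound of Azar and Touitou (FOCS~2018). Randomization thus reduces the competitive ratio exponentially.
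\end{abstract}

\section{Introduction}

A single machine receives jobs over time. When job~$j$ is released at time~$r_j$, the scheduler learns its size~$p_j$ and its weight~$w_j$. The scheduler may preempt jobs freely, and it pays the weighted flow time $\sum_j w_j(C_j-r_j)$, where $C_j$ is the completion time of~$j$. The competitive ratio of an online algorithm is the worst-case ratio between its expected cost and the cost of an optimal schedule. For randomized algorithms, the instance is always chosen by an oblivious adversary.

If all weights are equal, the Shortest Remaining Processing Time rule (SRPT) is optimal~\cite{Sch68}. For general weights, the known guarantees depend on the largest ratio $W$ between two weights, $P$ between two sizes, or $D$ between two densities~$w_j/p_j$. Chekuri, Khanna, and Zhu~\cite{CKZ01} obtained the ratio $O(\log^2P)$, Bansal and Dhamdhere~\cite{BD07} obtained $O(\log W)$, and Azar and Touitou~\cite{AT18} obtained $O(\log\min\{W,P,D\})$. All of these algorithms are deterministic, and we know of no better randomized one.

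A constant ratio is impossible. Bansal and Chan~\cite{BC09} proved the deterministic lower bound
\[
\Omega\Bigl(\min\Bigl\{\sqrt{\log W/\log\log W},\ \sqrt{\log\log P/\log\log\log P}\Bigr\}\Bigr),
\]
and Lindermayr~\cite{Lin26} recently proved that randomized algorithms have a ratio in
\begin{equation}\label{eq:lin}
\Omega\bigl(\min\{\log\log W,\ \log\log\log\min\{P,D,n\}\}\bigr)
\end{equation}
on instances with at most $n$ jobs. For randomized algorithms, this leaves an exponential gap in terms of~$W$ and a doubly exponential gap in terms of $P$ and~$D$. It also leaves open whether randomization helps by more than a constant factor.

\subsection{Our Results}

We close these gaps. Let $\mathcal I(W,P,D,n)$ be the class of instances with at most $n$ jobs whose weight, size, and density ratios are at most $W$, $P$, and~$D$. Logarithms are binary.

\begin{theorem}\label{thm:rand}
For all $W,P,D,n\ge16$, the best competitive ratio of a randomized online algorithm on $\mathcal I(W,P,D,n)$ is
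\[
\Theta\bigl(\min\{\log\log W,\ \log\log\log\min\{P,D,n\}\}\bigr).
\]
\end{theorem}

The lower bound is exactly \eqref{eq:lin}, which is~\cite[Theorem~1.2]{Lin26}. Our contribution is the algorithm. For deterministic algorithms, we improve both sides.

\begin{theorem}\label{thm:det}
For all $W,P,D,n\ge16$, the best competitive ratio of a deterministic online algorithm on $\mathcal I(W,P,D,n)$ is
\[
\Theta\bigl(\min\{\log W,\ \log\log\min\{P,D,n\}\}\bigr).
\]
\end{theorem}

Of the bounds in Theorem~\ref{thm:det}, only the upper bound $O(\log W)$ was known~\cite{BD07}. The two theorems show that the randomized ratio is, up to a constant factor, the logarithm of the deterministic ratio once the latter is large.

The algorithms need no advance knowledge of the three ratios.

\begin{theorem}\label{thm:unknown}
There are a randomized and a deterministic online algorithm whose competitive ratios are
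\[
O\bigl(\min\{\log\log W,\log\log\log\min\{P,D\}\}\bigr)
\quad\text{and}\quad
O\bigl(\min\{\log W,\log\log\min\{P,D\}\}\bigr),
\]
respectively, simultaneously for all $W,P,D\ge16$.
\end{theorem}

Our bounds in terms of~$n$ do use an upper bound on the number of jobs. We study only the competitive ratio and do not claim polynomial running time.

\subsection{Technical Overview}

At every time~$t$, we compare the weight of the unfinished jobs with the least weight $\opt_t$ that any schedule can leave unfinished at~$t$. Our algorithms divide the jobs into parts and decide online which part gets the machine. Each part, together with the time that it receives, is then a smaller problem of the same kind.

\paragraph{Splitting.}
Suppose that there are heavy jobs of weight~$1$ and light jobs of weight less than~$\eta$, and that we have a $c$-competitive algorithm for the light jobs. Let $f(\beta)$ be the value of $\opt_t$ when each heavy job is priced at~$\beta$ instead of~$1$. This function is concave, and its slope $f'(\beta)$ is the number of heavy jobs that an optimal solution leaves unfinished. We give a deterministic rule that divides the time so that at most $f'(\beta)$ heavy jobs remain and the light part has optimum at most $f(\beta)+\eta f'(\beta)$. There is no constant factor in front of $f(\beta)$, so the rule can be applied recursively. The rule prices heavy jobs at $\beta+\eta$, while the analysis follows a solution that is optimal for the price~$\beta$. The margin~$\eta$ absorbs the rounding errors caused by individual light jobs, which would otherwise accumulate over time.

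\paragraph{Random prices.}
For $\eta=1/c$, the unfinished weight is at most $c\,(f(\beta)+2\eta f'(\beta))$. If $\beta\le1$ is drawn with density proportional to $e^{\beta/(2\eta)}$, the expectation telescopes to at most $(1+e^{-\Omega(c)})\,c\,f(1)$. Hence $c=\Theta(\log k)$ is enough to sustain $k$ levels of recursion.

\paragraph{Blocks of weights.}
This argument needs a gap of order~$c$ between heavy and light weights. We create the gap by grouping the powers of two into blocks of $m=\Theta(\log c)$ and treating even and odd blocks separately. A level must now handle $m$ different heavy weights, which would lose a factor~$m$. To avoid this loss, we use a fixed price most of the time. With a small probability, we instead favor one of the $m$ weights and draw a random price. The savings from different heavy jobs are nearly submodular, so these rare runs pay for the loss in the common one.

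\paragraph{The other parameters.}
A deterministic reduction replaces the weight ratio by $O(\log P)$ or $O(\log D)$ and loses only a constant factor. It divides the time among ranges of weights so that each range has a small optimum and all ranges together have a small fractional weight. For the number of jobs, we first pad the jobs so that each range contains only $O(\log n)$ density classes.

\paragraph{The deterministic lower bound.}
We use the scheme of Bansal and Chan~\cite{BC09}, in which a heavy job follows a sequence of ever smaller subinstances, with checkpoints as in~\cite{Lin26}. The new element is an invariant for every prefix of a subinstance. It lets each round add $1/2$ to the gap while multiplying the weight ratio by only~$4$.

\subsection{Further Related Work}

The ratios $\Theta(k)$ and $\Theta(\log k)$ for $k$ weight classes mirror those of Meyerson's parking permit problem with $k$ permit types~\cite{Mey05}, for which Coester and Turoczy~\cite{CT26} recently obtained sharp constants. This analogy guided our algorithm, although we use no reduction between the problems. Exponentially distributed thresholds go back to randomized ski rental~\cite{KMMO94}. With speed augmentation, weighted flow time has a constant competitive ratio~\cite{BLMP06}. Offline, it has a polynomial-time approximation scheme~\cite{ARW23}, and Feige, Kulkarni, and Li~\cite{FKL19} reduced its approximation to instances with polynomially bounded parameters. Section~\ref{sec:n} plays a similar role online.

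\section{Preliminaries}\label{sec:prelim}

For a set~$S$ of jobs, $p(S)$ and $w(S)$ denote its total size and weight, and $S[s,t]$ denotes its jobs with release times in $[s,t]$. We write $S_t=S[0,t]$. Simultaneous releases are handled one by one in a fixed order. A quantity at time~$t$ is taken after all releases at~$t$, and a quantity at $t^-$ is taken before them. A job is \emph{active} from its release until its completion. The cost of a schedule is the integral of the total weight of its active jobs, which we call its \emph{active weight}. The optimal cost of an instance~$I$ is $\OPT(I)$.

A \emph{system} $(I,\cT)$ is a finite set~$I$ of jobs and a set~$\cT$ of \emph{available} times, which is a finite union of intervals $[a,b)$ with $b\le\infty$. Jobs can be processed only at available times, and an online algorithm learns at time~$t$ whether $t\in\cT$. An instance is a system with $\cT=[0,\infty)$. For $S\subseteq I$, let
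\begin{equation}\label{eq:backlog}
\ell_t(S)=\max_{0\le s\le t}\Bigl(p\bigl((I\setminus S)[s,t]\bigr)-\bigl|\cT\cap[s,t]\bigr|\Bigr).
\end{equation}
This is the work outside~$S$ that remains at time~$t$ if we ignore~$S$ and process the other jobs whenever possible. A set $S\subseteq I_t$ is a \emph{cover} at time~$t$ if $\ell_t(S)=0$, that is, if some schedule completes $I_t\setminus S$ by time~$t$. Define
\[
\opt_t=\min\{w(S):S\text{ is a cover at }t\}
\qquad\text{and}\qquad
\ell_t[B]=\min\{\ell_t(S):w(S)\le B\}\quad(B\ge0).
\]
Thus $\opt_t$ is the minimum active weight at~$t$ over all schedules. The following facts are immediate.

\begin{observation}\label{obs:backlog}
\begin{enumerate}[(a)]
\item We have $\ell_t[B]=0$ if and only if $B\ge\opt_t$.
\item Between releases, each of $\ell_t(S)$ and $\ell_t[B]$ decreases at unit rate while it is positive and time is available, and is constant otherwise.
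\item The release of~$j$ increases $\ell(S)$ by~$p_j$ if $j\notin S$ and leaves it unchanged if $j\in S$. The new function $\ell'$ satisfies $\ell'[B]\le\ell[B]+p_j$ and $\ell'[B+w_j]\le\ell[B]$.
\end{enumerate}
\end{observation}

An online algorithm is \emph{locally $c$-competitive} on a class of systems if, on every fixed system in the class and at every time~$t$, its expected active weight is at most $c\cdot\opt_t$. Since $\int_0^\infty\opt_t\dd t\le\OPT(I)$, it is then $c$-competitive on the instances in the class.

Suppose that each job is assigned to a part~$I^a$ when it is released. A \emph{split} is an online partition of~$\cT$ into sets~$\cT^a$, and it \emph{serves} part~$a$ during~$\cT^a$. We write $\ell^a_t$ and $\opt^a_t$ for the quantities of the system $(I^a,\cT^a)$. These do not depend on how the part uses its time. Between releases, the family of covers of a system can only grow. A rule that depends only on these families for the whole system and its parts therefore switches finitely often and defines a split.

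The next lemma is the balancing argument of Bansal and Dhamdhere~\cite{BD07}, stated for arbitrary parts.

\begin{lemma}[Balancing]\label{lem:balance}
The split that always serves a part with the largest value of $\opt^a_t$ satisfies $\opt^a_T\le\opt_T$ for all $a$ and~$T$.
\end{lemma}

\begin{proof}
Let $S$ be an optimal cover at~$T$. We show that $\sum_a\ell^a_t[w(S_t)]\le\ell_t(S)$ for $t\le T$. Releases preserve this inequality by Observation~\ref{obs:backlog}(c). If the left side is positive at an available time, then some part has $\opt^a_t>w(S_t)$. So does the served part, and the left side decreases at unit rate. At time~$T$ the right side is zero, which gives the claim.
\end{proof}

SRPT minimizes the number of active jobs at every time~\cite{Sch68}. This remains true for systems, as one sees by deleting the unavailable times from the time axis. Balancing parts of equal weight and running SRPT in each part therefore keeps the active weight of \emph{every part} at most~$\opt_t$. We call this algorithm \emph{balanced SRPT}.

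\section{Splitting Between Heavy and Light Jobs}\label{sec:split}

In this section, the jobs are partitioned into \emph{light} jobs~$I^L$ of weight at most~$u$ and \emph{heavy} jobs~$I^H$. Every heavy job~$j$ has a positive integer \emph{load}~$v_j$. For a set~$S$, let $w_L(S)$ be the weight of its light jobs and $v(S)$ the load of its heavy jobs. For $\beta\ge0$, define
\[
\pi_\beta(S)=w_L(S)+\beta\,v(S)
\qquad\text{and}\qquad
f_t(\beta)=\min\{\pi_\beta(S):S\text{ is a cover at }t\}.
\]
Given a split, let $\phi_t$ be the optimum of the light part at time~$t$, and let $\psi_t$ be the optimum of the heavy part with loads in place of weights. The function $\ell^H_t[\,\cdot\,]$ also refers to loads.

\paragraph{The rule.}
Fix a \emph{price} $\beta\ge0$ and a \emph{margin} $\eta>u$. At an available time~$t$, serve the light part if the whole system has a cover~$\hat S$ at~$t$ with
\begin{equation}\label{eq:rule}
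v(\hat S)\ge\psi_t
\qquad\text{and}\qquad
\pi_{\beta+\eta}(\hat S)\le\phi_t+u .
\end{equation}
Otherwise, serve the heavy part.

\begin{lemma}[Splitting]\label{lem:split}
For every time~$T$ and every cover~$S$ at~$T$ with $\pi_\beta(S)=f_T(\beta)$, this split satisfies
\[
\phi_T\le f_T(\beta)+\eta\,v(S)
\qquad\text{and}\qquad
\psi_T\le v(S).
\]
\end{lemma}

\begin{proof}
For $t\le T$, let
\[
B_t=\pi_{\beta+\eta}(S_t),\qquad a_t=\ell^L_t[B_t],\qquad b_t=\ell^H_t[v(S_t)],\qquad z_t=\ell_t(S).
\]
We prove the invariant
\begin{equation}\label{eq:inv}
a_t+b_t\le z_t .
\end{equation}
Since $z_T=0$, it gives $\phi_T\le B_T$ and $\psi_T\le v(S)$, as required. Releases preserve~\eqref{eq:inv} by Observation~\ref{obs:backlog}(c). Between releases, the three functions are piecewise linear with slopes $0$ and~$-1$. So let $t<T$ be an available time such that \eqref{eq:inv} holds on $[0,t]$ and $a_t+b_t=z_t>0$. It suffices to show that the term belonging to the served part is positive, because this term then decreases at unit rate.

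\emph{Case 1: the light part is served.} Suppose that $a_t=0$, so that $\phi_t\le B_t$. The cover~$\hat S$ in~\eqref{eq:rule} then has
\[
\pi_{\beta+\eta}(\hat S)\le\pi_{\beta+\eta}(S_t)+u .
\]
The set $S'=\hat S\cup(S\setminus S_t)$ has $\ell_t(S')=0\le\ell_t(S)$ and agrees with~$S$ on all later jobs, so it is a cover at~$T$. The optimality of~$S$ gives $\pi_\beta(\hat S)\ge\pi_\beta(S_t)$. Subtracting this from the previous inequality yields
\[
\eta\,v(\hat S)\le\eta\,v(S_t)+u .
\]
Loads are integers and $u<\eta$, so $\psi_t\le v(\hat S)\le v(S_t)$. Hence $b_t=0$, contradicting $a_t+b_t>0$.

\emph{Case 2: the heavy part is served.} Suppose that $b_t=0$. Then $v(S_t)\ge\psi_t$ and $a_t=z_t>0$. We derive a contradiction by constructing a cover that satisfies~\eqref{eq:rule}. Let $Y$ be an optimal cover of the light part at~$t$, so $w(Y)=\phi_t$.

We first show that $S_t\cup Y$ is a cover of the whole system. Let $t_0$ be the earliest time such that $a$ is positive throughout $[t_0,t]$. Then $a_{t_0^-}=0$. Consider the difference $e=z-a$ during $[t_0,t]$. It grows by~$p_j$ when a heavy job $j\notin S$ is released. It does not decrease at other releases or while the light part is served, and it decreases at rate at most one while the heavy part is served. As $e_t=0$, every $s\in[t_0,t]$ satisfies
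\[
e_{s^-}+p\bigl((I^H\setminus S)[s,t]\bigr)\le\bigl|\cT^H\cap[s,t]\bigr| .
\]
Since $Y$ covers the light part, we also have $p((I^L\setminus Y)[s,t])\le|\cT^L\cap[s,t]|$. Adding the two gives
\begin{equation}\label{eq:union}
e_{s^-}+p\bigl((I\setminus(S\cup Y))[s,t]\bigr)\le\bigl|\cT\cap[s,t]\bigr| .
\end{equation}
By the invariant, $e_{s^-}\ge0$, so for the set $S_t\cup Y$ the term of~\eqref{eq:backlog} with index~$s$ is nonpositive. For $s<t_0$, the jobs outside~$S$ released in $[s,t_0)$ have total size at most $|\cT\cap[s,t_0]|+z_{t_0^-}$. Since $z_{t_0^-}=e_{t_0^-}$, adding \eqref{eq:union} at~$t_0$ shows that this term is nonpositive as well. Thus $S_t\cup Y$ is a cover.

Next we discard the part of~$Y$ that is not needed. Form~$R$ by taking jobs of $Y\setminus S$, latest first, until $p(R)\ge z_t$ or none are left. Then $\hat S=S_t\cup R$ is a cover. Indeed, for every~$s$, either $R$ contains all of $(Y\setminus S)[s,t]$, or $p(R[s,t])\ge z_t=\ell_t(S)$. In both cases the term of~\eqref{eq:backlog} with index~$s$ is nonpositive.

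As $z_t>0$, the set~$R$ is not empty. Let $R^-$ be $R$ without the job taken last. Then
\[
\ell^L_t(Y\setminus R^-)\le p(R^-)<z_t=a_t=\ell^L_t[B_t],
\]
so $w(Y\setminus R^-)>B_t$. Therefore
\[
\pi_{\beta+\eta}(\hat S)=B_t+w(R)\le B_t+w(R^-)+u<\phi_t+u .
\]
Together with $v(\hat S)=v(S_t)\ge\psi_t$, this is~\eqref{eq:rule}. The rule thus serves the light part, a contradiction.
\end{proof}

We also need a property of the offline problem. Fix a time~$T$ and ignore all later jobs. For a set~$Z$ of heavy jobs, let $\Phi(Z)$ be the least weight of a set~$Y$ of light jobs such that $Z\cup Y$ is a cover at~$T$, or $\infty$ if there is no such set. The function~$\Phi$ is nonincreasing, and its decrements are nearly diminishing.

\begin{lemma}\label{lem:submod}
Let $Z\subseteq Z'\subseteq I^H$ with $\Phi(Z)<\infty$, and let $J\in I^H$. Then
\[
\Phi(Z')-\Phi(Z'\cup\{J\})\le\Phi(Z)-\Phi(Z\cup\{J\})+2u .
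\]
\end{lemma}

\begin{proof}
We may assume that $J\notin Z'$. Abbreviate $S[s,T]$ by $S[s]$, and let $d_Z(s)=p((I\setminus Z)[s])-|\cT\cap[s,T]|$. For a set~$Y$ of light jobs, $Z\cup Y$ is a cover if and only if $p(Y[s])\ge d_Z(s)$ for all $s\in[0,T]$. Adding~$J$ to~$Z$ lowers $d_Z(s)$ by~$p_J$ for $s\le r_J$ and does not change it for $s>r_J$.

Let $Y$ attain $\Phi(Z)$ and let $Y'$ attain $\Phi(Z'\cup\{J\})$. We build a set $Q\subseteq Y\setminus Y'$ in two steps.
\begin{enumerate}[1.]
\item Add jobs released after~$r_J$, earliest first. Stop as soon as $p(Q)\ge p_J$, or no such job is left, or
\begin{equation}\label{eq:viol}
p((Y\setminus Q)[s_1])<d_Z(s_1)\quad\text{for some }s_1>r_J .
\end{equation}
\item While $p(Q)<p_J$, add jobs released at or before~$r_J$, latest first, as long as there are any.
\end{enumerate}
Let $Q^-$ be $Q$ without the last job added in each step. Then $p(Q^-)<p_J$, and $Q^-$ does not satisfy~\eqref{eq:viol}. Hence $Z\cup\{J\}\cup(Y\setminus Q^-)$ is a cover, and
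\[
\Phi(Z\cup\{J\})\le\Phi(Z)-w(Q)+2u .
\]

It remains to show that $Z'\cup Y'\cup Q$ is a cover, since then $\Phi(Z')\le\Phi(Z'\cup\{J\})+w(Q)$. The condition at~$s$ holds by the choice of~$Y'$ if $s>r_J$ or $p(Q[s])\ge p_J$. So let $s\le r_J$ and $p(Q[s])<p_J$. Then Step~2 added all jobs of $Y\setminus Y'$ released in $[s,r_J]$, and Step~1 did not reach $p(Q)\ge p_J$. If Step~1 ran out of jobs, then $Y'\cup Q\supseteq Y[s]$, and we are done because $d_{Z'}\le d_Z$. Otherwise \eqref{eq:viol} holds. The last job of Step~1 was released at or after~$s_1$, so $Y'\cup Q$ contains all jobs of~$Y$ released in $[s,s_1)$. Consequently,
\begin{align*}
p((Y'\cup Q)[s])&\ge p(Y[s])-p((Y\setminus Q)[s_1])+p(Y'[s_1])\\
&\ge d_Z(s)-d_Z(s_1)+d_{Z'}(s_1)\ \ge\ d_{Z'}(s).
\end{align*}
The last step uses that $d_Z(s)-d_{Z'}(s)=p((Z'\setminus Z)[s])$ is nonincreasing in~$s$.
\end{proof}

\section{Constructing the Randomized Algorithm}\label{sec:alg}

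We first show how to add a block of heavy weights at an exponentially small loss, and then iterate this step.

\subsection{Adding a Block of Weights}

For an integer $m\ge14$, set
\[
N=2^{m-3},\qquad \eta=\frac1{12N},\qquad u=2^{-m-1}=\frac1{16N}.
\]
Then $u<\eta\le1/(8m^3)$.

\begin{lemma}\label{lem:block}
Consider systems whose heavy jobs have weights in $\{2^0,\dots,2^{m-1}\}$ and whose light jobs have weights in a given subset of $(0,u]$. Suppose that there is a locally $c$-competitive algorithm for systems of light jobs, where $c\ge12N$. Then there is a locally $c/(1-2^{-N})$-competitive algorithm for systems with both kinds of jobs.
\end{lemma}

\begin{proof}
A \emph{strategy} consists of a price and a load for each heavy weight. It splits the time by the rule~\eqref{eq:rule} with margin~$\eta$. On the light part, it runs the given algorithm with fresh random bits. On the heavy part, it runs balanced SRPT with one part for each of the $m$ weights, using loads in place of weights. We use the following strategies.
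\begin{itemize}
\item The \emph{plain} strategy has loads $v_j=w_j$ and price~$1/2$.
\item For $0\le a<m$ and $0\le i<N$, strategy $(a,i)$ has price $\beta_i=1/4-3\eta i$. Its loads are $v^a_j=w_j$ if $w_j=2^a$ and $v^a_j=mw_j$ otherwise.
\end{itemize}
We also put $\beta_N=1/4-3\eta N=0$. At the start, the algorithm picks the plain strategy with probability $1-1/m$ and strategy $(a,i)$ with probability $2^{-i-1}/(m^2(1-2^{-N}))$. These probabilities sum to one.

Fix a system and a time~$T$. Once the strategy is chosen, the split is deterministic. The light part is thus a fixed system, and its expected active weight is at most~$c\,\phi_T$. Let $Z$ be the set of heavy jobs in an optimal cover, and let $X$ be a set of heavy jobs minimizing $\Phi(X)+w(X)/2$. With $z=w(Z)$ and $x=w(X)$, we have
\begin{equation}\label{eq:XZ}
\Phi(X)+x/2\le\Phi(Z)+z/2=\opt_T-z/2 .
\end{equation}

\emph{The plain strategy.} The active heavy weight is at most $m\psi_T$. By Lemma~\ref{lem:split}, \eqref{eq:XZ}, and $1/c\le\eta$, the expected active weight is at most
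\begin{equation}\label{eq:plain}
c\,\bigl(\opt_T-z/2+(m+1)\eta x\bigr).
\end{equation}

\emph{The other strategies.} Let $f^a$ be the function $f_T$ for the loads~$v^a$. Under strategy $(a,i)$, each of the $m$ heavy parts has active load at most~$\psi_T$, so the active heavy weight is at most $\psi_T+(m-1)\psi_T/m\le2\psi_T$. Let $S$ attain $f^a(\beta_i)$. By Lemma~\ref{lem:split}, the expected active weight is at most
\[
c\,\bigl(f^a(\beta_i)+3\eta\,v^a(S)\bigr)\le c\,\bigl(2f^a(\beta_i)-f^a(\beta_{i+1})\bigr),
\]
where we used $f^a(\beta_{i+1})\le\pi_{\beta_{i+1}}(S)=f^a(\beta_i)-3\eta\,v^a(S)$. These bounds telescope:
\begin{equation}\label{eq:tele}
\sum_{i=0}^{N-1}2^{-i-1}\bigl(2f^a(\beta_i)-f^a(\beta_{i+1})\bigr)=f^a(1/4)-2^{-N}f^a(0)\le f^a(1/4).
\end{equation}

\emph{Summing over the weights.} Let $X_a$ consist of the jobs of weight~$2^a$ in~$X$. Add the jobs of $X_0,\dots,X_{m-1}$ to~$Z$ one at a time. When a job of~$X_a$ is added, Lemma~\ref{lem:submod} compares the decrease of~$\Phi$ with its decrease when only $Z$ and the earlier jobs of~$X_a$ are present. Summing gives
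\[
\sum_a\bigl(\Phi(Z)-\Phi(Z\cup X_a)\bigr)\ge\Phi(Z)-\Phi(Z\cup X)-2u|X|\ge\frac{x-z}2-\frac x8 ,
\]
by $\Phi(Z\cup X)\le\Phi(X)$, \eqref{eq:XZ}, $|X|\le x$, and $u\le1/16$. Since $f^a(1/4)\le\Phi(Z\cup X_a)+(mz+w(X_a))/4$ and $\Phi(Z)=\opt_T-z$, we obtain
\begin{equation}\label{eq:sum}
\sum_af^a(1/4)\le m(\opt_T-z)-\frac{x-z}2+\frac x8+\frac{m^2z+x}4\le m\,\opt_T+\frac{m^2z}4-\frac x8 .
\end{equation}

By \eqref{eq:plain}, \eqref{eq:tele}, and~\eqref{eq:sum}, the expected active weight of the algorithm is at most $c/(1-2^{-N})$ times
\[
\Bigl(1-\frac1m\Bigr)\Bigl(\opt_T-\frac z2+(m+1)\eta x\Bigr)+\frac1{m^2}\Bigl(m\,\opt_T+\frac{m^2z}4-\frac x8\Bigr).
\]
The coefficient of $\opt_T$ is~$1$. That of~$z$ is $\frac14-\frac{m-1}{2m}\le0$, and that of~$x$ is at most $m\eta-\frac1{8m^2}\le0$.
\end{proof}

\subsection{Iterative Construction}

\begin{theorem}\label{thm:W}
For every $W\ge16$, there are a locally $O(\log\log W)$-competitive randomized algorithm and a locally $O(\log W)$-competitive deterministic algorithm for systems with weight ratio at most~$W$.
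\end{theorem}

\begin{proof}
Round all weights up to powers of two, which loses a factor of~$2$. The first job determines a range of $k=O(\log W)$ consecutive exponents that contains the exponents of all jobs. Balanced SRPT is locally $k$-competitive, which is the deterministic bound of~\cite{BD07}.

For the randomized bound, let $m\ge14$ be the least integer for which $N=2^{m-3}$ satisfies $2^N\ge2k$. Then $N=O(\log\log W)$. Divide the exponents into at most $k$ blocks of $m$ consecutive integers, and consider the blocks of one parity. If the smallest weight in one of them is scaled to~$1$, then all weights in the lower blocks of this parity are at most~$2^{-m-1}$. We start with the empty set of weights, for which any algorithm is locally $12N$-competitive, and add the blocks in increasing order by Lemma~\ref{lem:block}. The resulting ratio is at most
\[
12N\,(1-2^{-N})^{-k}\le 12N/(1-k2^{-N})\le24N .
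\]
Finally, we split the time between the two parities by Lemma~\ref{lem:balance}. Including the rounding, the ratio is at most~$96N$.
\end{proof}

\section{Other Parameters and Extensions}\label{sec:other}

We reduce the other three parameters to the weight ratio. The reductions are deterministic, so they apply to both algorithms of Theorem~\ref{thm:W}.

\subsection{Size and Density Ratios}\label{sec:PD}

The \emph{rounded density} $\delta_j$ of a job is the largest power of two not exceeding~$w_j/p_j$. Each unit of work of~$j$ has \emph{mass}~$\delta_j$, so an unprocessed job has mass in $(w_j/2,w_j]$. Given a split, we simulate in each part a \emph{reference schedule}. It always processes an active job of highest rounded density and breaks ties in release order. For each rounded density, it has at most one partially processed active job. Let $\mu^a_t$ be the mass that remains in the reference schedule of part~$a$ at time~$t$.

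\begin{lemma}\label{lem:fluid}
For every assignment of the jobs to parts, there is a deterministic split such that $\max_a\opt^a_T\le2\,\opt_T$ and $\sum_a\mu^a_T\le2\,\opt_T$ for all~$T$.
\end{lemma}

The proof tracks the work that fits into a budget, in the manner of~\cite{BD07,AT18}. The difference is that one budget controls both quantities.

\begin{proof}
Fix the current time. Let $U_a=\ell^a(\emptyset)$ be the remaining work of part~$a$, and let $U=\sum_aU_a$. Arrange the remaining work of the reference schedule of part~$a$ on $[0,U_a]$ by increasing rounded density. Let $h_a(x)$ be the mass of $[0,x]$, and let $g_a(B)=U_a-\ell^a[B]$.

A \emph{plan} is a family of continuous nondecreasing functions $x_a\colon[0,\infty)\to[0,U_a]$ such that $x_a(0)=0$, $x_a(B)\le g_a(B)$, and $\sum_ah_a(x_a(B))$ grows at rate at most one in~$B$. The \emph{greedy} plan considers the parts with $x_a(B)<g_a(B)$ and advances at full rate one whose next unit has the smallest rounded density, with ties broken in a fixed order. Let $V(B)=\sum_ax_a(B)$ for the greedy plan.

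No plan has a larger sum at any~$B$. To see this, regard $B$ as time on an auxiliary machine. The unit at position~$x$ of part~$a$ is released when $g_a$ reaches~$x$, and its processing time is its mass. For every~$\delta$, the greedy plan works on units of rounded density at most~$\delta$ whenever one is waiting, so it maximizes the mass of such units finished by time~$B$. The finished work is a nonnegative linear combination of these masses.

Our split serves the part that the greedy plan advances last. Serving part~$a$ for a short time~$\eps$ removes the last $\eps$ units from $[0,U_a]$ and replaces $g_a$ by $\min\{g_a,U_a-\eps\}$. The new greedy plan is the old one without its final $\eps$ units, so $V$ becomes $\min\{V,U-\eps\}$. Between releases, the split thus traverses the greedy plan backwards. In particular, it switches finitely often, and $U=\ell(\emptyset)$ at all times.

Now let a job of size~$p$ and weight~$w$ be released in part~$a$, and mark the new functions by a tilde. We claim that
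\begin{equation}\label{eq:V}
\tilde V(B)\ge V(B)\qquad\text{and}\qquad\tilde V(B+2w)\ge V(B)+p .
\end{equation}
Observation~\ref{obs:backlog}(c) gives $\tilde g_a(B)\ge g_a(B)$ and $\tilde g_a(B+w)\ge g_a(B)+p$. On $[0,U_a]$, the slope of $\tilde h_a$ is at most that of~$h_a$, and $h_a(x)\le\tilde h_a(x+p)\le h_a(x)+w$. The old greedy plan is therefore still a plan, which proves the first inequality. For the second, delay the old plan by~$w$ and spend the same mass on each part as before. That is, for $B'\le B$ put $\tilde x_b(B'+w)=x_b(B')$ for $b\ne a$, and
\[
\tilde x_a(B'+w)=\tilde h_a^{-1}\bigl(h_a(x_a(B'))\bigr)\le x_a(B')+p\le\tilde g_a(B'+w).
\]
During $[B+w,B+2w]$, advance part~$a$ to $x_a(B)+p$, which takes additional mass at most~$w$. This proves~\eqref{eq:V}.

Let $S$ be an optimal cover at~$T$. Then $V(2w(S_t))\ge U-\ell_t(S)$ at every time $t\le T$. Releases preserve this by~\eqref{eq:V}. Between releases, the right side is nonincreasing and at most~$U$, so truncating $V$ at~$U$ preserves it too. At time~$T$, the greedy plan therefore finishes all work by $B=2\,\opt_T$. Hence the total mass is at most~$B$, and $g_a(B)=U_a$, which means $\opt^a_T\le B$.
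\end{proof}

For $K\ge16$, the $b$th \emph{weight range} is $[K^b,K^{b+1})$, where $b\in\mathbb Z$. A set of jobs is \emph{$K$-sparse} if its jobs in each weight range have at most $K$ distinct rounded densities.

\begin{lemma}\label{lem:sparse}
Suppose that the jobs are assigned at release to $K$-sparse groups. There is a randomized algorithm under which every group has expected active weight $O(\log\log K)\cdot\opt_T$ at every time~$T$. A deterministic algorithm achieves $O(\log K)\cdot\opt_T$.
\end{lemma}

\begin{proof}
Form one part for each group and weight range. Split the time by Lemma~\ref{lem:fluid}, and run Theorem~\ref{thm:W} with $W=K$ on each part. Fix a group, index its parts by~$b$, and let $\Lambda=2\,\opt_T$. It suffices to show that $\sum_b\opt^b_T\le6\Lambda$.

Every part has $\opt^b_T\le\Lambda$. This forces $\opt^b_T=0$ if $K^b>\Lambda$. At most two indices satisfy $K^b\le\Lambda<K^{b+2}$, and they contribute at most~$2\Lambda$. For the remaining indices, we use that the active jobs of the reference schedule form a cover. At most $K$ of them are partially processed, so $\opt^b_T\le2\mu^b_T+K^{b+2}$. Summing over all $b$ with $K^{b+2}\le\Lambda$ gives at most $2\Lambda+2\Lambda$.
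\end{proof}

Within one weight range, the density ratio is at most $\min\{KP,D\}$, so there are at most $\log\min\{KP,D\}+2$ rounded densities. The set of all jobs is thus $K$-sparse for $K=4\log\min\{P,D\}$. Lemma~\ref{lem:sparse} gives the following.

\begin{theorem}\label{thm:PD}
For every $R\ge16$, there are a locally $O(\log\log\log R)$-competitive randomized algorithm and a locally $O(\log\log R)$-competitive deterministic algorithm for systems whose size ratio or density ratio is at most~$R$.
\end{theorem}

\subsection{Number of Jobs}\label{sec:n}

Let $I$ be an instance with at most $n$ jobs, where $n\ge16$. Put $M=2n^2$, $\Gamma=M^4$, and $Q=\max_jw_jp_j$. Note that $Q\le\sum_jw_jp_j\le\OPT(I)$. A \emph{padding} of~$I$ is obtained by adding jobs of size zero, up to a total of at most $n^2$ jobs, and then increasing the size of every job~$j$ by some $\theta_j\le Q/(\Gamma w_j)$.

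\begin{lemma}\label{lem:padding}
If $\opt'_t$ is the minimum weight of a cover of a padding of~$I$ at time~$t$, then $\int_0^\infty\opt'_t\dd t\le14\,\OPT(I)$.
\end{lemma}

\begin{proof}
Here $p_j$ denotes the size before padding. Fix an optimal schedule of~$I$ with completion times~$C_j$, and let $C_j=r_j$ for the added jobs. Let $\Delta_j=Q/(Mw_j)$, so that $\theta_j\le\Delta_j/M^3$.

For a time~$t$ and an integer~$h$, let $E_h(t)$ consist of the jobs with $M^{h-1}\le p_j\le M^{h+1}$ that receive at least $M^{h-1}$ processing in the \emph{window} $[t-M^h,t]$. Let $S(t)$ contain all jobs with $r_j\le t<C_j+\Delta_j$. For every~$h$ such that $E_h(t)$ receives at least $M^h/4$ processing in its window, let $S(t)$ also contain a lightest job of~$E_h(t)$.

The jobs of the first kind contribute at most $\OPT(I)+n^2Q/M\le2\,\OPT(I)$ to $\int w(S(t))\dd t$. The job chosen for~$h$ has weight at most $4M^{-h}\sum_jw_jy_j(t)$, where $y_j(t)$ is the processing of~$j$ in the window and the sum is over the jobs with $M^{h-1}\le p_j\le M^{h+1}$. We have $\int y_j(t)\dd t=M^hp_j$, and each job occurs for at most three values of~$h$. So the jobs of the second kind contribute at most $12\sum_jw_jp_j\le12\,\OPT(I)$.

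It remains to show that $S(t)$ is a cover of the padding. Fix $s\le t$, and let $G$ be the set of jobs outside $S(t)$ released in $[s,t]$. We may assume that $G\ne\emptyset$. Let $j$ be a lightest job of~$G$, and choose~$h$ with $M^h\le\Delta_j<M^{h+1}$. Then
\[
\sum_{i\in G}\theta_i\le n^2\Delta_j/M^3\le M^{h-1}.
\]
The optimal schedule completes~$G$ within $[s,t]$, and this interval contains the window because $s\le C_j\le t-\Delta_j$. It therefore suffices to find $M^{h-1}$ time in the window that is not spent on~$G$.

If a job was chosen for~$h$, then its processing provides this time. Otherwise, consider a job $i\in G$ that is processed in the window. It has $t-M^h\le C_i\le t-\Delta_i$, so $p_i\le Q/w_i=M\Delta_i\le M^{h+1}$. Thus $i$ belongs to $E_h(t)$ or receives less than $M^{h-1}$ processing in the window. In total, $G$ receives at most $M^h/4+nM^{h-1}\le M^h-M^{h-1}$ processing there.
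\end{proof}

\begin{theorem}\label{thm:n}
For every $n\ge16$, there are an $O(\log\log\log n)$-competitive randomized algorithm and an $O(\log\log n)$-competitive deterministic algorithm for instances with at most $n$ jobs.
\end{theorem}

\begin{proof}
We build a padding online. The current \emph{phase} is the integer~$\kappa$ such that the largest product $w_jp_j$ seen so far lies in $[\Gamma^\kappa,\Gamma^{\kappa+1})$. When $j$ arrives, we update~$\kappa$ and release a copy of~$j$ with size $p_j+\Gamma^{\kappa-1}/w_j$. Whenever $\kappa$ increases, we also release a new copy of size $\Gamma^{\kappa-1}/w_j$ for every job~$j$ that arrived in a phase at most $\kappa-2$. Every copy of~$j$ has weight~$w_j$ and size at least~$p_j$. Each job has at most $n$ copies and $\Gamma^\kappa\le Q$, so the copies form a padding.

Group the copies by the phase in which they are released. In group~$\kappa$, the product of weight and size lies in $[\Gamma^{\kappa-1},2\Gamma^{\kappa+1}]$. The density ratio within one weight range of the group is thus at most $2K^2\Gamma^2$, and the groups are $K$-sparse for some $K=O(\log n)$.

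Run Lemma~\ref{lem:sparse} on the copies, and process an unfinished job whenever one of its copies is processed. If a job is active, so are all its released copies, and one of them belongs to group $\kappa$ or $\kappa-1$ for the current phase~$\kappa$. The expected active weight at time~$t$ is therefore $O(\log\log K)\cdot\opt'_t$, or $O(\log K)\cdot\opt'_t$ in the deterministic case. Lemma~\ref{lem:padding} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rand} and of the upper bound in Theorem~\ref{thm:det}]
Use whichever of Theorems \ref{thm:W}, \ref{thm:PD}, and~\ref{thm:n} gives the smallest ratio. The matching randomized lower bound is~\eqref{eq:lin}.
\end{proof}

\subsection{Unknown Ratios}

\begin{proof}[Proof of Theorem~\ref{thm:unknown}]
For $g\ge1$, let $x_g=2^{2^{2^g}}$ in the randomized case and $x_g=2^{2^{g+1}}$ in the deterministic case. When a job arrives, find the least~$g$ such that the jobs seen so far have weight ratio at most~$x_g$, size ratio at most~$2^{x_g}$, or density ratio at most~$2^{x_g}$. Assign the job to the part indexed by~$g$ and by the first of these conditions that holds. Every part satisfies its condition, so Theorem \ref{thm:W} or~\ref{thm:PD} gives a locally $O(2^g)$-competitive algorithm for it.

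Split the time by Lemma~\ref{lem:balance}. The resulting ratio is $O(2^G)$, where $G$ is the largest index used. If $G>1$, then $\min\{W,\log P,\log D\}>x_{G-1}$, which gives the stated bounds.
\end{proof}

\section{The Deterministic Lower Bound}\label{sec:lower}

All times are available in this section. Fix an integer $k\ge1$, and for $0\le r\le k$ define
\[
c_r=1+r/2,\qquad \eps_r=6^{r-k}/12,\qquad \gamma_r=(2/\eps_0)^{3^r}.
\]

\begin{lemma}\label{lem:lower}
For every $r\le k$, every $\sigma>0$, and every deterministic online algorithm, there are an instance~$I$ with weights in $\{4^0,\dots,4^r\}$, a time~$\tau$ after all its releases, an integer $1\le q\le4^r$, and \emph{scales} $s_1\ge\dots\ge s_q$ with the following properties for all $1\le i\le q$.
\begin{enumerate}[(i)]
\item Each of $\tau$, $p(I)$, and $s_1$ is at most $\eps_r\sigma$. Moreover, $s_i\ge\sigma\gamma_r^{-i}$, and every job has size at least $\sigma\gamma_k^{-4^{r+1}}$.
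\item We have $\ell_\tau[i]\le\eps_rs_i$ and $\ell_\tau[q]=0$.
\item In the schedule of the algorithm, the jobs with remaining size at least~$s_i$ at time~$\tau$ have total weight at least $c_ri-4^r$. For $i=q$, they have total weight at least $c_rq$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $r=0$, release one job of weight~$1$ and size $\eps_0\sigma$ at time~$0$, and let $q=1$ and $\tau=s_1=\eps_0\sigma/2$. For the step from $r$ to $r+1$, write $\eps=\eps_r$, $c=c_r$, and $w=4^{r+1}$. Note that $1\le c\le w/4$.

\emph{Concatenation.} We release instances of level~$r$ one after another. The first has parameter~$\sigma$. Each further instance starts at the final time of its predecessor and uses the last scale of its predecessor as its parameter. The induction hypothesis applies each time, because the algorithm induces a deterministic online algorithm on the new jobs if we count work on older jobs as idling. We stop once there are at least $2w$ scales in total. Denote them by $s_1\ge s_2\ge\cdots$, and let $\tau$ be the final time. By~(i), $s_i\ge\sigma\gamma_r^{-i}$.

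The parameters shrink by a factor of at least $1/\eps$ each time. Hence the concatenation has total size and duration at most $V=2\eps\sigma$, and the instances after the one containing~$s_i$ have total size and duration at most~$2\eps s_i$. Apply (ii) and~(iii) at~$s_i$ to the instance containing it, and at the last scale to every earlier instance. This gives
\begin{equation}\label{eq:concat}
\ell_\tau[i]\le3\eps s_i,
\end{equation}
and a set~$R_i$ of weight at least $ci-w/4$ whose jobs have remaining size at least $(1-2\eps)s_i$ at time~$\tau$.

\emph{The heavy job.} At time~$\tau$, release a job~$J$ of size~$V$ and weight~$w$. For $1\le i\le2w$, let $t_i=\tau+V+3\eps s_i$. Consider the schedule of the algorithm without further releases. Let $b\le2w$ be the largest index such that $J$ has remaining size less than $\eps s_b$ at time~$t_b$, or $b=0$ if there is none. Put $e=\min\{b+1,2w\}$, and define
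\[
\tau'=t_e,\qquad q'=\min\{b+1,w\},\qquad s'_i=s_i/2\ \ (i<q'),\qquad s'_{q'}=\eps s_e .
\]
We verify the three properties for these values.

(i) The upper bounds hold because $2V+3\eps s_1\le6\eps\sigma=\eps_{r+1}\sigma$. We have $e\le2q'$, $\eps\ge1/\gamma_r$, and $\gamma_{r+1}=\gamma_r^3$, which gives $s'_i\ge\sigma\gamma_{r+1}^{-i}$ for all $i\le q'$. Each concatenated instance has parameter at least $\sigma\gamma_k^{-2w}$, so all sizes are at least $\sigma\gamma_k^{-3w}$.

(ii) At least $V$ time passes after the release of~$J$. By~\eqref{eq:concat}, $\ell_{\tau'}[i]\le3\eps s_i=\eps_{r+1}s'_i$ for $i<q'$. If $b<w$, then $q'=e$, and \eqref{eq:concat} and the choice of~$t_e$ give $\ell_{\tau'}[q']=0$. Otherwise $q'=w$, and $\{J\}$ is a cover because the other jobs have total size at most~$V$.

(iii) If $b\ge1$, then the jobs other than~$J$ receive less than $4\eps s_b$ processing during $[\tau,t_b]$, and $\tau'\le t_b$. So for $i\le b$, the jobs of~$R_i$ have remaining size at least $(1-6\eps)s_i\ge s_i/2$ at time~$\tau'$. For $i<q'$, their weight is at least $ci-w/4\ge(c+\frac12)i-w$, as required.

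The jobs with remaining size at least $s'_{q'}$ include~$R_b$, where $R_0=\emptyset$. If $b<2w$, they also include~$J$, by the maximality of~$b$. Their weight is thus at least $cb+3w/4$ if $b<2w$, and at least $2cw-w/4$ if $b=2w$. For $b<w$, we have
\[
cb+3w/4\ge c(b+1)+w/2\ge(c+\tfrac12)q' .
\]
For $b\ge w$, both bounds are at least $cw+3w/4\ge(c+\frac12)q'$.
\end{proof}

To pass from active weight to flow time, we use the standard stream of short jobs in the following form.

\begin{lemma}[{\cite[Lemma~3.3]{Lin26}}]\label{lem:flood}
Let all jobs of~$I$ be released before~$\tau$, let $M>0$, and let $L$ be a positive multiple of $d=1/(2M)$. Form $\hat I$ by releasing one more job of size~$d$ and weight~$1/2$ at each of the times $\tau,\tau+d,\dots,\tau+L-d$. Then
\[
\OPT(\hat I)\le L\,(\opt_\tau+\tfrac12)+w(I)(\tau+p(I)),
\]
where $\opt_\tau$ refers to~$I$. If a deterministic online algorithm on~$I$ leaves jobs of total weight at least~$M$ with remaining size at least~$1$ at time~$\tau$, then its cost on~$\hat I$ is at least~$LM$.
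\end{lemma}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:det}]
Apply Lemma~\ref{lem:lower} with $r=k$ and $\sigma=\gamma_k^{4^{k+1}}$. Then $\log\sigma=2^{O(k)}$, and all sizes and scales lie in $[1,\sigma]$. In particular, $I$ has at most $\sigma$ jobs. Moreover, $\opt_\tau\le q$.

Apply Lemma~\ref{lem:flood} with $M=c_kq$ and $L=\lceil2w(I)(\tau+p(I))\rceil$. This is a multiple of $1/(2M)$ because $2M$ is an integer. The algorithm pays at least $Lc_kq$, while $\OPT(\hat I)\le L(q+1)\le2Lq$. Its competitive ratio is therefore at least $c_k/2>k/4$.

The instance~$\hat I$ has weight ratio at most $2\cdot4^k$. Its size ratio, density ratio, and number of jobs are at most $\sigma^{O(1)}=2^{2^{O(k)}}$. Hence there is an absolute constant~$C$ such that $\hat I\in\mathcal I(W,P,D,n)$ for
\[
k=\bigl\lfloor\min\{\log W,\log\log\min\{P,D,n\}\}/C\bigr\rfloor,
\]
provided that $k\ge1$. If $k=0$, the trivial lower bound of~$1$ suffices.
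\end{proof}

\begin{thebibliography}{KMMO94}

\bibitem[ARW23]{ARW23}
A.~Armbruster, L.~Rohwedder, and A.~Wiese.
A PTAS for minimizing weighted flow time on a single machine.
In \emph{STOC}, 2023. arXiv:2208.03127.

\bibitem[AT18]{AT18}
Y.~Azar and N.~Touitou.
Improved online algorithm for weighted flow time.
In \emph{FOCS}, 2018. arXiv:1712.10273.

\bibitem[BC09]{BC09}
N.~Bansal and H.-L.~Chan.
Weighted flow time does not admit $O(1)$-competitive algorithms.
In \emph{SODA}, 2009.

\bibitem[BD07]{BD07}
N.~Bansal and K.~Dhamdhere.
Minimizing weighted flow time.
\emph{ACM Transactions on Algorithms} 3(4), Article~39, 2007.

\bibitem[BLMP06]{BLMP06}
L.~Becchetti, S.~Leonardi, A.~Marchetti-Spaccamela, and K.~Pruhs.
Online weighted flow time and deadline scheduling.
\emph{Journal of Discrete Algorithms} 4(3), 2006.

\bibitem[CKZ01]{CKZ01}
C.~Chekuri, S.~Khanna, and A.~Zhu.
Algorithms for minimizing weighted flow time.
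In \emph{STOC}, 2001.

\bibitem[CT26]{CT26}
C.~Coester and A.~Turoczy.
Primal-dual online algorithms for the parking permit problem.
In \emph{ESA}, 2026. arXiv:2607.08262.

\bibitem[FKL19]{FKL19}
U.~Feige, J.~Kulkarni, and S.~Li.
A polynomial time constant approximation for minimizing total weighted flow-time.
In \emph{SODA}, 2019.

\bibitem[KMMO94]{KMMO94}
A.~R.~Karlin, M.~S.~Manasse, L.~A.~McGeoch, and S.~Owicki.
Competitive randomized algorithms for nonuniform problems.
\emph{Algorithmica} 11(6), 1994.

\bibitem[Lin26]{Lin26}
A.~Lindermayr.
Weighted flow time does not admit constant-competitive randomized algorithms.
arXiv:2611.30319, 2026.

\bibitem[Mey05]{Mey05}
A.~Meyerson.
The parking permit problem.
In \emph{FOCS}, 2005.

\bibitem[Sch68]{Sch68}
L.~Schrage.
A proof of the optimality of the shortest remaining processing time discipline.
\emph{Operations Research} 16(3), 1968.

\end{thebibliography}

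\end{document}
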